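\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\X{\mathbf{X}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pr}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{\Large\textbf{\textsc{On completeness of compact Ricci-flat Lorentz manifolds and the compact Ehlers--Kundt problem}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that compact Ricci-flat Lorentz manifolds can be geodesically incomplete in every dimension at least $4$. The examples are quotients of pp-waves by groups that rescale the parallel lightlike vector field. We then determine all Ricci-flat standard pp-waves, other than plane waves, that admit a compact quotient. They form an explicit family of incomplete spaces, which in dimension $4$ has one member up to homothety. It follows that the Ehlers--Kundt conjecture, recently disproved on $\R^4$, holds in every dimension for compact manifolds covered by a pp-wave. This was known when the parallel field descends to the quotient. Finally, we show that compactness and Ricci-flatness imply completeness in signature $(p,q)$ exactly when $pq=0$ or $p+q\le3$.
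\end{abstract}

\tableofcontents

\section{Introduction}
Let $M$ be a compact Lorentz manifold with vanishing Ricci tensor. We ask whether $M$ is geodesically complete. There are two reasons to do so.
\begin{itemize}
\item[1)] Compact flat Lorentz manifolds are complete, and the vacuum Einstein equation is the most natural weakening of flatness.
\item[2)] Ehlers and Kundt \cite{EK} conjectured in 1962 that plane waves are the only complete Ricci-flat pp-waves, ``no matter which topology one chooses''. For compact topology, this requires deciding which quotients of pp-waves are complete.
\end{itemize}
All manifolds below are smooth, connected and without boundary.

\subsection{Brief history}
Carri\`ere \cite{Car} proved the completeness of compact flat Lorentz manifolds, and Klingler \cite{Kli} extended it to constant curvature. In particular, our question has a positive answer in dimension at most $3$. Leistner and Schliebner \cite{LS} proved that compact pp-waves are complete, and that the Ricci-flat ones are plane waves. Mehidi and Zeghib \cite{MZ} obtained completeness for every compact Lorentz manifold with a parallel lightlike vector field. Many incomplete compact Lorentz manifolds are known, including locally homogeneous ones \cite{BM,DZ,HM}. To our knowledge, no Ricci-flat example has been given.

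On $\R^4$, the Ehlers--Kundt conjecture holds for polynomially bounded profiles by Flores and S\'anchez \cite{FS}. Cairo has recently disproved it in general \cite{Cai1}, and has proved it under a causality assumption \cite{Cai2}. The compact result of \cite{LS} requires the parallel vector field to be defined on the compact manifold itself; see also the discussion in \cite[Section 1]{MZ}. A compact quotient of a pp-wave need not have this property, because deck transformations may multiply the field by a constant. This is the case we treat, and it is where completeness fails.

\begin{theorem}\label{T:example}
In every dimension at least $4$ there is a compact, time-orientable, analytic, Ricci-flat Lorentz manifold with incomplete timelike, lightlike and spacelike geodesics. Along each of its incomplete geodesics, the curvature is unbounded in a parallel frame. The metric can be chosen arbitrarily $C^\infty$-close to a flat one.
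\end{theorem}

In dimension $4$ the manifold is the product of a compact $\Sol$-manifold with a circle. The metric on its universal cover $\R^4$ is
\begin{equation}\label{E:model}
2\,du\,dv+2e^{z}\cos w\;du^2+dz^2+dw^2 .
\end{equation}
This vacuum solution is classical: it is one of the pp-waves with additional symmetries, see \cite{EK} and \cite[Section 24.5]{Exact}. Its hypersurface $w=0$ carries an incomplete left-invariant metric on $\Sol$, of the kind studied in \cite{BM}. What we add is that \eqref{E:model} has compact quotients, and that this property characterizes it.

\subsection{Ricci-flat pp-waves with a compact quotient}

\begin{defi}
A \emph{weak pp-wave} is a Lorentz manifold with a parallel lightlike line field $\ell$ for which the leaves of $\ell^\perp$ are flat. It is a \emph{pp-wave} if $\ell$ is spanned by a parallel vector field $V$. It is a \emph{plane wave} if $\nabla_YR=0$ for all $Y\in\ell^\perp$. A \emph{standard pp-wave} $\X_U$ is the space $\R\times\R^n\times\R$ with the metric
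\[
g=2\,du\,dv+2U(u,x)\,du^2+|dx|^2 .
\]
\end{defi}

A \emph{compact quotient} of $\X_U$ is a manifold $\Gamma\backslash\X_U$, where $\Gamma\subset\Isom(\X_U)$ acts freely, properly discontinuously and cocompactly. We do not assume that $\Gamma$ preserves $V=\partial_v$.

\begin{defi}
An \emph{exponential wave} is a standard pp-wave with $x=(z,w)\in\R\times\R^{n-1}$ and
\[
U=e^{\lambda z}P(w),\qquad \lambda>0,\qquad \Delta P=-\lambda^2P,
\]
where $P\not\equiv0$ is periodic under a lattice of $\R^{n-1}$.
\end{defi}

\begin{theorem}\label{T:class}
A Ricci-flat standard pp-wave that admits a compact quotient is a plane wave or is isometric to an exponential wave. Conversely, every exponential wave is Ricci-flat, is incomplete, and admits compact quotients.
\end{theorem}

Our approach is the one used by Hanounah \cite{Han} for symmetric pp-waves of signature $(2,n)$. One treats separately the flat lightlike leaves and the action of the fundamental group on the space of leaves. A complete transverse flow relates the two, and cohomological dimension restricts the group. In \cite{Han} the group acts on the space of leaves by translations, up to finite index, and this leads to completeness. Here it acts by affine maps, and we show that one dilation forces the metric to be flat or exponential.

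\subsection{Applications}
\subsubsection{The compact Ehlers--Kundt problem}

\begin{theorem}\label{T:EK}
Let $M$ be a compact, non-flat, Ricci-flat weak pp-wave of any dimension. The following are equivalent.
\begin{itemize}
\item[(i)] $M$ is geodesically complete.
\item[(ii)] The universal cover of $M$ is a standard plane wave.
\item[(iii)] On $M$ or on a double cover, $\ell$ is spanned by a parallel vector field.
\end{itemize}
In particular, every compact complete Ricci-flat manifold covered by a pp-wave is a plane wave or is flat.
\end{theorem}

The implications from (iii) are due to Leistner and Schliebner. The new statement is that completeness implies both their hypothesis and their conclusion.

\subsubsection{Dimension four}

\begin{theorem}\label{T:4d}
Let $M$ be a compact quotient of a $4$-dimensional Ricci-flat standard pp-wave which is not a plane wave. Then, up to homothety, $M$ is finitely covered by
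\[
(\Gamma_0\backslash\Sol)\times(\R/2\pi k\Z)
\]
with the metric \eqref{E:model}, where $\Gamma_0$ is a cocompact lattice of $\Sol$ and $k\geq1$ is an integer.
\end{theorem}

\subsubsection{Arbitrary signature}

\begin{theorem}\label{T:sign}
All compact Ricci-flat manifolds of signature $(p,q)$ are geodesically complete if and only if $pq=0$ or $p+q\le3$.
\end{theorem}

\subsection{Open questions}
Theorem \ref{T:EK} makes no assumption on the universal cover. Our description of the \emph{incomplete} manifolds does assume that this cover is standard. We do not know whether that is automatic.

\begin{question}
Is every compact Ricci-flat weak pp-wave covered by a standard pp-wave?
\end{question}

\subsection{Organization of the article}
Section \ref{S:geo} describes the geodesics and isometries of standard pp-waves. Theorem \ref{T:example} is proved in Section \ref{S:ex}. In Section \ref{S:cover} we show that a complete Ricci-flat weak pp-wave has a standard universal cover. Section \ref{S:class} contains the proofs of Theorems \ref{T:class} and \ref{T:EK}. Theorems \ref{T:4d} and \ref{T:sign} are proved in Sections \ref{S:4d} and \ref{S:sign}.

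\section{Geometry of standard pp-waves}\label{S:geo}

\subsection{Curvature and geodesics}
Let $f$ be the gradient and $Q$ the Hessian of $U$ with respect to $x$. Apart from
\[
\nabla_{\partial_u}\partial_u=(\partial_uU)\,\partial_v-\sum_if_i\,\partial_i,\qquad
\nabla_{\partial_i}\partial_u=\nabla_{\partial_u}\partial_i=f_i\,\partial_v,
\]
all covariant derivatives of coordinate fields vanish. The curvature is determined by
\[
R(\partial_i,\partial_u)\partial_u=-\sum_jQ_{ij}\partial_j,\qquad R(\partial_i,\partial_u)\partial_j=Q_{ij}\partial_v .
\]
Thus $\Ric=-(\Delta_xU)\,du^2$. The space $\X_U$ is flat when $Q=0$, and is a plane wave exactly when $Q$ does not depend on $x$. The geodesic equations are
\begin{equation}\label{E:geod}
\ddot u=0,\qquad \ddot x=\dot u^2f(u,x),\qquad \ddot v=-\dot u^2\,\partial_uU-2\dot u\,\langle f,\dot x\rangle .
\end{equation}

\subsection{Isometries}
Consider the transformations of $\R\times\R^n$ of the form
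\begin{equation}\label{E:map}
\varphi(u,x)=(au+b,\;Ax+c(u)),\qquad a\neq0,\quad b\in\R,\quad A\in \operatorname{O}(n),\quad c\in C^\infty(\R,\R^n).
\end{equation}
Given $U$ and $\varphi$, define $\tilde f$ by $a^2\tilde f\circ\varphi=Af+c''$. Then $\tilde f$ is the $x$-gradient of some function $\tilde U$. Extend $\varphi$ by
\[
v\mapsto a^{-1}\big(v-\langle c'(u),Ax\rangle+d(u)\big).
\]
The pullback of the metric of $\X_{\tilde U}$ is the standard metric with profile
\[
a^2\tilde U\circ\varphi-\langle c'',Ax\rangle+d'+\tfrac12|c'|^2 .
\]
This profile has $x$-gradient $f$, so it equals $U$ for a suitable function $d$. Hence $\varphi$ lifts to an isometry $\X_U\to\X_{\tilde U}$. We call such an isometry a \emph{change of coordinates}. In particular, adding a function of $u$ to $U$ does not change the isometry class.

Let $G$ be the group of maps \eqref{E:map} with $\tilde f=f$, that is,
\begin{equation}\label{E:sym}
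a^2f(au+b,\,Ax+c(u))=Af(u,x)+c''(u).
\end{equation}

\begin{lemma}\label{L:isom}
If $\X_U$ is not flat, every isometry induces an element of $G$, and the resulting morphism $\Isom(\X_U)\to G$ is onto. Its kernel is the flow of $V$. An isometry inducing \eqref{E:map} sends $V$ to $a^{-1}V$.
\end{lemma}

\begin{proof}
A parallel field is annihilated by the curvature. Looking at a point where $Q\ne0$, we see that it is orthogonal to $V$. If it is also lightlike, it is a multiple of $V$. So an isometry sends $V$ to $a^{-1}V$ for some constant $a$, and it pulls $du=g(V,\cdot)$ back to $a\,du$.

The classes of the $\partial_i$ form a parallel orthonormal frame of $V^\perp/V$. The isometry acts on this frame by a constant matrix $A$, so it induces a map of the form \eqref{E:map}. It preserves the equations \eqref{E:geod}, which gives \eqref{E:sym}. Surjectivity was shown above. Finally, a map $v\mapsto v+h(u,x,v)$ is isometric only if $du\,dh=0$, that is, only if $h$ is constant.
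\end{proof}

Let $J_r=(Q,\partial_xQ,\dots,\partial_x^rQ)$. It takes values in a Euclidean space of tensors on which $\operatorname{O}(n)$ acts isometrically. Differentiating \eqref{E:sym} in $x$ gives
\begin{equation}\label{E:jet}
a^2J_r(au+b,\,Ax+c(u))=A\cdot J_r(u,x).
\end{equation}

\subsection{The space of leaves}
The leaves of $V^\perp$ are the levels of $u$, so the space of leaves is $\R$. The group $G$ acts on it through the morphism $\pi:G\to\Aff(\R)$, $\pi(\varphi)(u)=au+b$. We also write $\pi$ for the induced morphism on $\Isom(\X_U)$. We call $\varphi$ a \emph{dilation} if $|a|\neq1$. The same distinction between translations and dilations is used by Derdzinski and Terek \cite{DT}.

\begin{lemma}\label{L:density}
Let $|a|\neq1$ and $s>0$. A continuous function $\rho$ on $\R$ satisfying $|a|^s\rho(au+b)=\rho(u)$ vanishes identically.
\end{lemma}

\begin{proof}
Replacing the affine map by its inverse, we may assume $|a|<1$. The iterates $u_k$ of $u$ converge to the fixed point, so $\rho(u)=|a|^{sk}\rho(u_k)\to0$.
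\end{proof}

\section{Incomplete compact models}\label{S:ex}
In this section $\X_U$ is an exponential wave. It is Ricci-flat, since $\Delta_xU=e^{\lambda z}(\lambda^2P+\Delta P)=0$.

\subsection{Compact quotients}
The maps
\[
(u,v,z)\mapsto\big(e^{t}u+b,\;e^{-t}v+d,\;z-2t/\lambda\big),\qquad t,b,d\in\R,
\]
form a copy of $\Sol=\R\ltimes\R^2$ acting simply transitively on $\R^3$. They preserve $du\,dv$, $e^{\lambda z}du^2$ and $dz^2$, so they are isometries of $\X_U$.

Take a matrix of $\operatorname{SL}_2(\Z)$ with eigenvalues $e^{\pm\tau}$, $\tau>0$. Diagonalizing it gives a lattice of the $(b,d)$-plane which is invariant under $\operatorname{diag}(e^\tau,e^{-\tau})$. Together with the element $(t,b,d)=(\tau,0,0)$, it generates a cocompact lattice $\Gamma_0$ of $\Sol$. If $\Lambda_P$ is a lattice of periods of $P$, then
\begin{equation}\label{E:quot}
M=(\Gamma_0\backslash\Sol)\times(\R^{n-1}/\Lambda_P)
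\end{equation}
is a compact quotient of $\X_U$. It is time-orientable, because the deck group multiplies $V$ by positive constants.

\subsection{Incompleteness}

\begin{pr}\label{P:incomplete}
An exponential wave has geodesics of each causal type that are incomplete in both directions. Along every incomplete geodesic, the curvature is unbounded in a parallel frame.
\end{pr}

\begin{proof}
By \eqref{E:geod}, geodesics with $\dot u=0$ are complete. We normalize the others by $\dot u=1$. Then $\mathcal E=\frac12|\dot x|^2-U$ is constant. Since $\partial_zU=\lambda U$, we get
\[
\ddot z=\lambda U=\lambda\big(\tfrac12|\dot x|^2-\mathcal E\big).
\]
Suppose that $\mathcal E=-m^2/2$ with $m>0$. Then $\ddot z\ge\frac\lambda2(\dot z^2+m^2)$, and therefore
\[
\frac{d}{dt}\arctan\frac{\dot z}{m}\ \ge\ \frac{\lambda m}{2}.
\]
So the geodesic is defined on an interval of length at most $2\pi/(\lambda m)$.

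The function $P$ is nonzero and has mean zero, so it is positive somewhere. Starting at such a point with $\dot x=0$ gives $\mathcal E<0$. The initial value of $\dot v$ is free, so the squared length $2\dot v+2U+|\dot x|^2$ can be negative, zero or positive.

Now let $\alpha$ be any incomplete geodesic, with $\dot u=1$. If $\dot x$ were bounded near a finite endpoint, then $x$, $\dot v$ and $v$ would be bounded there by \eqref{E:geod}, and $\alpha$ would extend. Hence $U=\frac12|\dot x|^2-\mathcal E$ is unbounded along $\alpha$. The unit field $Y=\partial_z-\dot z\,\partial_v$ is parallel along $\alpha$, and
\[
g(R(Y,\dot\alpha)\dot\alpha,Y)=-\partial_z^2U=-\lambda^2U .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:example}]
For $n\ge2$ and $\varepsilon>0$, take $\lambda=1$ and $P=\varepsilon\cos w_1$, and apply Proposition \ref{P:incomplete} to the universal cover of \eqref{E:quot}. As $\varepsilon\to0$, these metrics on $M$ converge smoothly to the flat metric $2\,du\,dv+|dx|^2$.
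\end{proof}

For the metric \eqref{E:model}, one incomplete lightlike geodesic is
\[
(u,v,z,w)=\big(t,\ 4/t,\ \log(2/t^2),\ 0\big),\qquad t>0 .
\]
The element $(\tau,0,0)$ of $\Gamma_0$ acts on it by $t\mapsto e^\tau t$, so its image in $M$ is a closed curve.

\section{Structure of the universal cover}\label{S:cover}

\begin{pr}\label{P:standard}
The universal cover of a geodesically complete Ricci-flat weak pp-wave is isometric to a standard pp-wave, with $\ell=\R\,\partial_v$.
\end{pr}

In \cite{LS} and \cite[Section 4]{Han}, the space of leaves is identified with $\R$ using a vector field $W$ on the compact manifold with $g(V,W)=1$. There is no such field when the deck group rescales $V$. We use the geodesic flow in its place.

\begin{proof}
Let $X$ be the universal cover.

\medskip\noindent\textbf{The parallel field.}
Flatness of the leaves and skew-symmetry give $R(Y,Y')=0$ for all $Y,Y'\in\ell^\perp$. Let $V$ be a local section of $\ell$, and let $g(V,W)=1$. For $Y\in\ell^\perp$ we have
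\[
0=\Ric(Y,W)=g(R(W,Y)W,V)=-g(R(W,Y)V,W).
\]
As $R(W,Y)V$ lies in $\ell$, it vanishes. So the connection on $\ell$ is flat, and $\ell$ is spanned on $X$ by a parallel field $V$. Write $g(V,\cdot)=du$.

\medskip\noindent\textbf{The leaves.}
The set $Z=\{\xi\in TX: du(\xi)=1\}$ is a bundle of affine spaces over $X$. The geodesic flow preserves $Z$, is complete, and increases $u$ at unit speed. For each level $F$ of $u$, it therefore gives a diffeomorphism $\R\times Z|_F\to Z$. Hence $F$ is homotopy equivalent to $X$, and so it is connected and simply connected. It is also totally geodesic, complete and flat. Thus $\exp_p:T_pF\to F$ is an affine diffeomorphism for every $p\in F$.

\medskip\noindent\textbf{The coordinates.}
Choose a geodesic $\alpha$ with $u(\alpha(t))=t$. Choose parallel orthonormal fields $E_1,\dots,E_n$ along $\alpha$, orthogonal to $\dot\alpha$ and $V$. By the previous step,
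\[
\Phi(u,x,v)=\exp_{\alpha(u)}\Big(\sum_ix_iE_i(u)+vV\Big)
\]
is a smooth bijection $\R^{n+2}\to X$. The fields $\partial_i\Phi$ and $\partial_v\Phi=V$ are parallel along each leaf, so $g(\partial_i\Phi,\partial_j\Phi)=\delta_{ij}$.

Along the geodesic $s\mapsto\Phi(u,sx,sv)$, with velocity $T\in V^\perp$, the field $Y=\partial_u\Phi$ is a Jacobi field with $Y(0)=\dot\alpha$ and $Y'(0)=0$. We have
\[
\frac{d^2}{ds^2}\,g(Y,\partial_i\Phi)=g(R(T,Y)T,\partial_i\Phi)=g(R(T,\partial_i\Phi)T,Y)=0 ,
\]
so $g(\partial_u\Phi,\partial_i\Phi)=0$. The function $2U=g(\partial_u\Phi,\partial_u\Phi)$ does not depend on $v$, since $V$ is parallel. Hence $\Phi^*g$ is the metric of $\X_U$. In particular it is nondegenerate, and $\Phi$ is an isometry.
\end{proof}

\section{Classification of the models}\label{S:class}

The goal of this section is the following statement.

\begin{pr}\label{P:main}
Let $\X_U$ be Ricci-flat and non-flat, and let $\Gamma\backslash\X_U$ be a compact quotient. If $\Gamma$ contains a dilation, then $\X_U$ is isometric to an exponential wave.
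\end{pr}

\subsection{Strategy of the proof}
Cohomological dimension shows that $\Gamma$ preserves no leaf. So $\Gamma$ contains two contractions of the space of leaves with different fixed points. After splitting off a Euclidean factor, we compare the exponential growth of the semigroup they generate with the polynomial growth of $\R^n$. This produces a flow of isometries transverse to the leaves. Conjugating that flow by a contraction shows that $U$ can be chosen independent of $u$. Bieberbach's theorem then determines $U$.

We use two classical results.

\begin{fact}[{see \cite[Chapter I]{Kob}}]\label{F:frames}
The isometry group of a pseudo-Riemannian manifold is a Lie group, and it acts properly on the bundle of orthonormal frames.
\end{fact}

\begin{fact}[Bieberbach]\label{F:Bieb}
In a discrete cocompact group of isometries of Euclidean space, the translations form a lattice of finite index.
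\end{fact}

\subsection{The action on the space of leaves}

\begin{lemma}\label{L:nofix}
The group $\pi(\Gamma)$ has no fixed point, and all its orbits are dense in $\R$.
\end{lemma}

\begin{proof}
The quotient $\Gamma\backslash\X_U$ is a closed aspherical manifold of dimension $n+2$, so $H^{n+2}(\Gamma;\Z/2)\ne0$. If $\Gamma$ preserved a leaf $F\cong\R^{n+1}$, then $\Gamma\backslash F$ would be an aspherical manifold of dimension $n+1$ with the same fundamental group. This is impossible.

Passing to a power of a dilation, we find $\gamma_0\in\Gamma$ with ratio $a_0\in(0,\frac12)$. By the first paragraph, some conjugate $\gamma_1$ of $\gamma_0$ has a different fixed point on $\R$. Then $\pi(\gamma_1\gamma_0^{-1})$ is a nontrivial translation. Its conjugates by powers of $\pi(\gamma_0)$ are arbitrarily short, so all orbits are dense.
\end{proof}

After an affine change of $u$, we have
\begin{equation}\label{E:contr}
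\pi(\gamma_0)(u)=a_0u,\qquad \pi(\gamma_1)(u)=a_0u+1-a_0 .
\end{equation}
From now on we replace $\Gamma$ by its image in $G$. We will use only that it acts cocompactly on $\R\times\R^n$ and contains two elements satisfying \eqref{E:contr}.

\subsection{Splitting off a Euclidean factor}
Set
\[
K(u)=\{e\in\R^n:\ \partial_eQ(u,\cdot)\equiv0\},\qquad K_r(u,x)=\{e\in\R^n:\ \partial_eJ_r(u,x)=0\}.
\]

\begin{lemma}\label{L:K}
The subspace $K=K(u)$ does not depend on $u$, and $Qe=0$ for every $e\in K$. There is an integer $r$ such that $K_r=K$ at every point.
\end{lemma}

\begin{proof}
The function $U$ is harmonic in $x$, hence analytic in $x$. So at each point the decreasing sequence $K_r(u,x)$ stabilizes at $K(u)$. By \eqref{E:jet}, these subspaces are equivariant under $G$; for instance $K(au+b)=AK(u)$.

Let $k$ be the minimum of $\dim K(u)$. Each function $\dim K_r$ is upper semicontinuous, so the set where $\dim K(u)=k$ is open. It is nonempty and invariant, so it is all of $\R$ by Lemma \ref{L:nofix}. The sets $\{\dim K_r=k\}$ therefore form an increasing cover of $\R\times\R^n$ by $\Gamma$-invariant open sets. By cocompactness, one of them is the whole space.

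For this $r$, the subspace $K(u)=K_r(u,0)$ is the kernel of a smooth family of linear maps of constant rank. So it is a smooth curve in a Grassmannian. Its speed $\rho$, for an $\operatorname{O}(n)$-invariant metric, satisfies $a_0\rho(a_0u)=\rho(u)$. By Lemma \ref{L:density}, $K(u)$ is constant.

For $e\in K$, the symmetry of the third derivatives of $U$ shows that $Qe$ does not depend on $x$. The norm $\rho(u)$ of $Q|_K$ satisfies $a_0^2\rho(a_0u)=\rho(u)$. It vanishes by Lemma \ref{L:density}.
\end{proof}

Write $x=(y,y')\in K^\perp\oplus K$. By the lemma, $U=U_1(u,y)+\langle e(u),y'\rangle$ for some curve $e$ in $K$. A change of coordinates $y'\mapsto y'+c(u)$ with $c''=-e$ removes the second term. Thus $\X_U=\X_{U_1}\times K$, where $\X_{U_1}$ is Ricci-flat and non-flat.

Each element of $\Gamma$ induces a map of $\R\times K^\perp$ satisfying \eqref{E:sym} for $U_1$. The induced action is cocompact and still satisfies \eqref{E:contr}. Moreover, the product of an exponential wave with a Euclidean space is an exponential wave. So \emph{we may assume $K=0$.} With $r$ as in Lemma \ref{L:K}, put $J=J_{r+1}$. Then, at every point,
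\begin{equation}\label{E:nondeg}
J\neq0\quad\text{and}\quad e\mapsto\partial_eJ\ \text{ is injective.}
\end{equation}

\subsection{A transverse flow of isometries}

\begin{lemma}\label{L:proper}
Let $C\subset\R\times\R^n$ be compact. The set $G_C=\{\varphi\in G:\varphi(C)\cap C\neq\emptyset\}$ is contained in the image of a compact subset of $\Isom(\X_U)$.
\end{lemma}

\begin{proof}
Let $\varphi(p)=q$ with $p=(u,x)$ and $q$ in $C$. By \eqref{E:jet}, $a^2|J(q)|=|J(p)|$. So $a$ and $a^{-1}$ are bounded in terms of $C$. Differentiating \eqref{E:jet} in $u$ gives
\[
a^3\,\partial_uJ(q)+a^2\,\partial_{c'(u)}J(q)=A\cdot\partial_uJ(p).
\]
By \eqref{E:nondeg}, $c'(u)$ is bounded as well.

Let $\hat\varphi$ be the lift of $\varphi$ sending $(p,0)$ to $(q,0)$. The entries of its differential at $(p,0)$ are expressed through $a^{\pm1}$, $A$ and $c'(u)$, except for the $\partial_v$-component $\nu$ of $d\hat\varphi(\partial_u)$. Comparing the lengths of $\partial_u$ and its image gives
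\[
2a\nu+2a^2U(q)+|c'(u)|^2=2U(p),
\]
so $\nu$ is bounded too. The lemma follows from Fact \ref{F:frames}.
\end{proof}

The next proof adapts the classical argument that a resilient leaf of a codimension one foliation has exponential growth; compare \cite{Pla}.

\begin{lemma}\label{L:flow}
There is a one-parameter group of isometries of $\X_U$ acting on the space of leaves by $u\mapsto u+t$.
\end{lemma}

\begin{proof}
The maps \eqref{E:contr} send $[0,1]$ to two disjoint subintervals. Let $D\geq1$ bound the functions $|c|$ of $\gamma_0$ and $\gamma_1$ on $[0,1]$. For each of the $2^k$ positive words $\omega$ of length $k$ in $\gamma_0,\gamma_1$, write $\omega(0,0)=(u_\omega,x_\omega)$. The numbers $u_\omega\in[0,1]$ are pairwise distinct, and $|x_\omega|\le Dk$.

The word $\omega$ maps $\{0\}\times\R^n$ isometrically onto $\{u_\omega\}\times\R^n$. So there is $y_\omega$ with
\[
\omega(0,y_\omega)=(u_\omega,0),\qquad |y_\omega|\le Dk .
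\]
The ball of radius $Dk$ is covered by $O(k^n)$ balls of diameter $1$. Hence there is a set $\Omega_k$ of words, with $\#\Omega_k\to\infty$, such that $|y_\omega-y_{\omega'}|\le1$ for all $\omega,\omega'\in\Omega_k$.

Fix $\omega\in\Omega_k$. For $\omega'\in\Omega_k$, the element $\omega'\omega^{-1}$ sends $(u_\omega,0)$ to a point $(u_{\omega'},x)$ with $|x|\le1$. These elements have distinct images under $\pi$. They all lie in $G_C$, where $C=[0,1]\times\{|x|\le1\}$. So $\pi(G_C)$ is infinite.

A compact subset of a Lie group meets only finitely many components. By Lemma \ref{L:proper}, the image under $\pi$ of the identity component of $\Isom(\X_U)$ is therefore nontrivial. It is a connected Lie subgroup of $\Aff(\R)$, so it either contains the translations or has exactly one fixed point. Since it is normalized by $\pi(\Gamma)$, such a point would be fixed by both maps \eqref{E:contr}. So it contains the translations, and we lift their generator to the Lie algebra of $\Isom(\X_U)$.
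\end{proof}

\begin{lemma}\label{L:auto}
After a change of coordinates, $f$ does not depend on $u$.
\end{lemma}

\begin{proof}
Write $\gamma_0(u,x)=(a_0u,Ax+c(u))$. The series
\[
e(u)=\sum_{j\ge0}A^{-j-1}\big(c(a_0^ju)-c(0)\big)
\]
converges locally uniformly with all derivatives, and $Ae(u)+c(0)=c(u)+e(a_0u)$. After the change of coordinates $x\mapsto x+e(u)$, we therefore have
\[
\gamma_0(u,x)=(a_0u,\sigma x),\qquad \sigma x=Ax+c(0).
\]

Let $\varphi_t\in G$ be the flow given by Lemma \ref{L:flow}. Its generator has the form $\partial_u+(Lx+\eta(u))\cdot\partial_x$, with $L$ skew-symmetric. Differentiating \eqref{E:sym} at $t=0$ gives
\begin{equation}\label{E:inf}
\partial_uf+Q\,(Lx+\eta)=Lf+\eta'' .
\end{equation}
The flow $\gamma_0^{-k}\varphi_{a_0^kt}\gamma_0^k$ also lies in $G$ and acts by $u\mapsto u+t$. So \eqref{E:inf} also holds with $L$ and $\eta$ replaced by
\[
L_k=a_0^kA^{-k}LA^k,\qquad \eta_k(u)=a_0^kA^{-k}\big(L\sigma^k(0)+\eta(a_0^ku)\big).
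\]
Since $|\sigma^k(0)|=O(k)$, the quantities $L_k$, $\eta_k(u)$ and $\eta_k''(u)$ tend to $0$. In the limit we get $\partial_uf=0$.
\end{proof}

\subsection{Determination of the profile}

\begin{proof}[Proof of Proposition \ref{P:main}]
We have reduced to the case $f=f(x)$ and $K=0$. Differentiating \eqref{E:jet} in $u$ now gives $\partial_{c'(u)}Q\equiv0$. So $c$ is constant for every element of $G$.

Let $S$ be the group of Euclidean isometries $\sigma x=Ax+c$ such that
\[
f\circ\sigma=e^{\psi(\sigma)}Af\qquad\text{for some }\psi(\sigma)\in\R .
\]
Since $f$ is analytic and nonzero, $S$ is closed and $\psi:S\to\R$ is a continuous morphism. By \eqref{E:sym}, each element of $\Gamma$ gives an element of $S$ with $e^\psi=a^{-2}$. So $S$ acts cocompactly on $\R^n$, and $\psi\neq0$.

\medskip\noindent\textbf{The identity component of $S$.}
The function $\min_{|e|=1}|\partial_eJ|/|J|$ is continuous, positive and $S$-invariant. So it is bounded below by some $\kappa>0$. Let $Y(x)=Lx+\eta$ belong to the Lie algebra of $S$. Then $\partial_{Y(x)}J=d\psi(Y)J+L\cdot J$, and hence
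\[
\kappa\,|Y(x)|\,|J|\le|\partial_{Y(x)}J|\le\mathrm{const}\cdot|J| .
\]
Thus $Y$ is bounded, which means $L=0$. So $S^\circ$ is a vector space of translations. The kernel of $\psi$ on $S^\circ$ lies in $K=0$, so $\dim S\le1$.

\medskip\noindent\textbf{A lattice of translations.}
If $S$ is discrete, put $S'=S$. Otherwise $\psi$ maps $S^\circ$ isomorphically onto $\R$, and we put $S'=\psi^{-1}(\Z)$. In both cases $S'$ is discrete and cocompact, and $\psi(S')\neq0$. By Fact \ref{F:Bieb}, $S'$ contains a lattice $\Lambda$ of translations on which $\psi$ is nontrivial. Write $\psi|_\Lambda=\langle\xi,\cdot\rangle$, with $\xi\in\R^n\setminus\{0\}$.

\medskip\noindent\textbf{Fourier expansion.}
The function $e^{-\langle\xi,x\rangle}f$ is $\Lambda$-periodic. So, with $\Lambda^*$ the dual lattice,
\[
f=\sum_{k\in2\pi\Lambda^*}f_k\,e^{\langle\xi+ik,\,x\rangle},\qquad f_k\in\mathbb C^n .
\]
Since $f$ is harmonic, $f_k=0$ unless $|k|=|\xi|$ and $k\perp\xi$. In particular the sum is finite. Since $f$ is a gradient, $f_k=p_k(\xi+ik)$ with $p_k\in\mathbb C$. Up to a function of $u$, we obtain
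\[
U=e^{\langle\xi,x\rangle}P,\qquad P=\sum_kp_k\,e^{i\langle k,x\rangle}.
\]
Put $\lambda=|\xi|$ and $z=\langle\xi,x\rangle/\lambda$. The function $P$ is real and nonzero, depends only on $w\in\xi^\perp$, and satisfies $\Delta P=-\lambda^2P$. Its frequencies lie in a discrete subgroup of $\xi^\perp$, hence in a lattice of $\xi^\perp$. So $P$ is periodic.
\end{proof}

\subsection{Summary}

\begin{proof}[Proof of Theorem \ref{T:class}]
Let $\Gamma\backslash\X_U$ be a compact quotient. We may assume that $\X_U$ is not flat. If $\Gamma$ contains a dilation, we apply Proposition \ref{P:main}. Otherwise we are in the situation of \cite{LS}. By \eqref{E:jet}, the function $|Q|$ is then $\Gamma$-invariant, hence bounded. As $Q$ is harmonic in $x$, Liouville's theorem shows that $\X_U$ is a plane wave. The converse was proved in Section \ref{S:ex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:EK}]
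Assume (i). By Proposition \ref{P:standard}, the universal cover is standard. It is not an exponential wave, by Proposition \ref{P:incomplete}. So Theorem \ref{T:class} gives (ii).

Assume (ii). Then $\rho=|Q|$ is a nonzero function of $u$ alone, and $a^2\rho(au+b)=\rho(u)$ for every deck transformation. Lemma \ref{L:density} gives $a=\pm1$, which is (iii).

Finally, (iii) implies (i) because compact pp-waves are complete \cite[Theorem B]{LS}.

For the last assertion, let $M$ be compact, complete, Ricci-flat, non-flat and covered by a pp-wave. Its universal cover is standard by Proposition \ref{P:standard}. By Lemma \ref{L:isom}, the line field $\R V$ descends to $M$. So $M$ is a weak pp-wave satisfying (i).
\end{proof}

\section{Geometric classification in dimension four}\label{S:4d}

\begin{proof}[Proof of Theorem \ref{T:4d}]
By Theorem \ref{T:class}, the universal cover is an exponential wave with $n=2$. So $P$ is a positive multiple of $\cos\lambda(w-w_0)$. After a homothety and a translation in $(z,w)$, the metric is \eqref{E:model}.

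Here $K=0$, so as above the elements of $G$ have the form $(u,x)\mapsto(au+b,\sigma x)$. Since $|f|=e^z$, equation \eqref{E:sym} gives $\sigma(z,w)=(z-2\log|a|,\ \pm w+w_1)$. Its $z$-component then gives $w_1\in2\pi\Z$. By Lemma \ref{L:isom}, the isometry group contains $\Sol\times2\pi\Z$ with index $4$. After passing to a finite cover, $\Gamma$ is a cocompact lattice of this subgroup.

As $\Sol$ is open in $\Sol\times2\pi\Z$, the group $\Gamma_0=\Gamma\cap\Sol$ is a cocompact lattice of $\Sol$. It contains a lattice of $\R^2$ and an element with $t\ne0$, so its centralizer in $\Sol$ is trivial. Its normalizer is therefore discrete, and contains $\Gamma_0$ with finite index.

Choose $(s,2\pi j)\in\Gamma$ with $j>0$. Then $s$ normalizes $\Gamma_0$, so $s^m\in\Gamma_0$ for some $m\geq1$. Thus $\Gamma$ contains $\Gamma_0\times2\pi jm\Z$. This subgroup is cocompact, so it has finite index.
\end{proof}

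\section{Further discussion: other signatures}\label{S:sign}

\begin{proof}[Proof of Theorem \ref{T:sign}]
If $pq=0$, completeness follows from the Hopf--Rinow theorem. If $pq\ne0$ and $p+q\le3$, a Ricci-flat metric is flat and, up to sign, Lorentz. It is complete by \cite{Car}.

Let $pq\neq0$ and $p+q\ge4$. If $\max(p,q)\ge3$, we take the product of the $4$-dimensional manifold of Theorem \ref{T:example} with a flat torus of suitable signature, and reverse the sign if necessary. It remains to treat signature $(2,2)$. For this we use a suspension of the type found in \cite{DZ,DT}, with parameters chosen to make the Ricci tensor vanish.

The polynomial $t^3-40t^2-1$ has one real root $\mu>40$ and two non-real roots $\mu^{-1/2}e^{\pm i\theta}$, with $0<\theta<\pi$. Put $\beta=\theta/\log\mu$. Then $0<\beta<\pi/\log40<\sqrt3/2$. So there is $m>0$ with $\beta^2(m+1)^2=3m$. Let $R_s$ be the rotation of $\R^2$ by the angle $s$. On $\{u>0\}\times\R\times\R^2$, consider the metric
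\[
g=2\,du\,dv+h_u,\qquad h_u=u^{-1}R_{\beta\log u}^{\,*}\big(dx_1^2-m\,dx_2^2\big),
\]
which has signature $(2,2)$. For a metric of this form, $\Ric=-(\tr B'+\tr B^2)\,du^2$, where $B=\frac12h_u^{-1}\partial_uh_u$. Here $uB$ is conjugate to
\[
-\frac12\,I+\frac{\beta(m+1)}2\begin{pmatrix}0&-1\\ 1/m&0\end{pmatrix}.
\]
It follows that
\[
u^2(\tr B'+\tr B^2)=1+\frac12-\frac{\beta^2(m+1)^2}{2m}=0 .
\]

The metric is invariant under the translations in $(v,x)$ and under
\[
\delta(u,v,x)=(\mu u,\ \mu^{-1}v,\ \mu^{1/2}R_{-\theta}x).
\]
The action of $\delta^{-1}$ on $(v,x)$ is conjugate to the companion matrix of our polynomial, which lies in $\operatorname{SL}_3(\Z)$. So it preserves a lattice $\Lambda\subset\R^3$. The quotient by $\langle\delta\rangle\ltimes\Lambda$ is a $3$-torus bundle over the circle, and in particular is compact. The curves $t\mapsto(t,v_0,x_0)$, $t>0$, are incomplete geodesics.
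\end{proof}

\end{document}
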